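\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Hilb{\mathrm{Hilb}}
\def\FS{\mathrm{FS}}
\def\Lie{\mathrm{Lie}}
\def\Aff{\mathrm{Aff}}
\def\Ric{\mathrm{Ric}}
\def\tr{\mathrm{tr}}
\def\ini{\mathrm{in}}
\def\NA{\mathrm{NA}}
\def\Mr{M_{\mathrm{rel}}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cU{\mathcal{U}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\ddb{i\partial\bar\partial}
\def\uS{\underline{S}}
\def\om{\omega}
\def\ep{\varepsilon}

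\begin{document}

\title[Uniform Chow stability of extremal K\"ahler manifolds]{Uniform Chow stability and balanced metrics on extremal K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the normalized relative Chow stability thresholds of a polarized manifold converge to the coercivity threshold of its relative Mabuchi energy. An extremal metric exists if and only if the manifold is relatively Chow stable uniformly in the level, and if and only if it carries relatively balanced metrics of bounded energy at infinitely many levels. Neither the uniformity nor the energy bound can be dropped: we give a smooth surface that is Chow stable at all large levels and has no extremal metric.
\end{abstract}

\maketitle

\section{Introduction}

Donaldson \cite{Don01} approximated constant scalar curvature K\"ahler (cscK) metrics by balanced metrics, on polarized manifolds with discrete automorphism group. Sano and Tipler \cite{ST} extended this to all extremal metrics by means of $\sigma$-balanced metrics. These theorems give a stability property at each large level $k$, but they do not measure it, and they go in one direction only. In this paper we determine the amount of stability as $k\to\infty$, and we turn the theorem of \cite{ST} into an equivalence.

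Let $(X,L)$ be a polarized manifold of dimension $n\geq1$. Fix a maximal compact torus $T$ in the group of automorphisms of $X$ that lift to $L$, and a lift of its action. Fix a $T$-invariant metric $h_0$ on $L$ whose curvature $\om\in2\pi c_1(L)$ is positive. Let $\cH^T$ be the space of smooth $T$-invariant functions $\phi$ with $\om_\phi=\om+\ddb\phi>0$, and let $\mu_\phi$ be the probability measure proportional to $\om_\phi^n$. The metric $\om_\phi$ is \emph{extremal} when the gradient of its scalar curvature is holomorphic, or equivalently when $\phi$ is critical for the relative Mabuchi energy $\Mr$.

Let $\Aff$ be the space of affine functions on $\Lie(T)^*$. It acts on $\cH^T$ through the complexified torus $T^c$ and the additive constants, and the extremal vector field corresponds to an element $\ell_{ex}\in\Aff$. With $E$ the Monge--Amp\`ere energy, put
$$
J(\phi)=\sup_X\phi-E(\phi),\qquad J_T(\phi)=\inf_{\ell\in\Aff}J(\ell\cdot\phi).
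$$
The functional $J$ differs from Aubin's by a bounded amount. It is known that an extremal metric exists exactly when the \emph{coercivity threshold}
$$
\delta=\sup\{\gamma\in\R \mid \Mr-\gamma J_T\text{ is bounded below on }\cH^T\}
$$
is positive; see Section \ref{sec:setup} for references and normalizations.

We now describe the finite dimensional side. Let $V_k=H^0(X,L^k)$ and $N_k=\dim V_k$, and let $\tau=N_k^{-1}\tr$ be the normalized trace. Denote by $\cB_k^T$ the space of $T$-invariant inner products on $V_k$. We use the maps
$$
\Hilb_k(\phi)(s,s)=\int_X|s|^2e^{-k\phi}d\mu_\phi,\qquad
\FS_k(H)=\frac1k\log\Big(\frac1{N_k}\sum_i|s_i|^2\Big),
$$
where $(s_i)$ is $H$-orthonormal and $|\cdot|$ is given by $h_0^k$. For an $H$-self-adjoint operator $a$ we write $H[a]=H(e^{-ka}\cdot,\cdot)$. Set $H_k^0=\Hilb_k(0)$, and let $\cA_k$ be the space of $H_k^0$-self-adjoint operators commuting with $T$. Every $H\in\cB_k^T$ equals $H_k^0[a_H]$ for a unique $a_H\in\cA_k$. For $\ell\in\Aff$, let $\ell^{(k)}$ act by $\ell(\alpha/k)$ on the subspace of $V_k$ of $T$-weight $\alpha$. The analogues of $J$ and $J_T$ are
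$$
j(a)=\lambda_{\max}(a)-\tau(a),\qquad j_T(a)=\min_{\ell\in\Aff}j(a+\ell^{(k)}).
$$

A \emph{weight} $w_k$ is an operator acting by a positive scalar on each weight space of $V_k$. We say that $H\in\cB_k^T$, or $\FS_k(H)$, is \emph{$w_k$-balanced} if $\Hilb_k\circ\FS_k(H)=H(w_k\cdot,\cdot)$. These $H$ are the minimizers of the \emph{relative balancing energy}
$$
F_k(H)=2k\big(E(\FS_k(H))-\tau(w_ka_H)\big).
$$
A sequence of weights is \emph{admissible} if, $m_0$ being the moment map of $\om$,
\begin{align}
&\tau(w_k\ell^{(k)})=\int_X\ell(m_0)\,d\mu_0\quad\text{for all }\ell\in\Aff,\label{eq:A1}\\
&\|2k(1-w_k)-\ell_{ex}^{(k)}\|_{op}\to0.\label{eq:A2}
\end{align}
Condition \eqref{eq:A1} is necessary for the existence of a $w_k$-balanced metric. The $\sigma_k$-balanced metrics of \cite{ST} correspond to one admissible sequence (Lemma \ref{lem:weights}). The slope
$$
F_k^\infty(a)=\lim_{t\to\infty}t^{-1}F_k(H_k^0[ta])
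$$
is a normalized relative Chow weight, and we define the \emph{Chow threshold} at level $k$ by
$$
\delta_k=\inf\{F_k^\infty(a)/j_T(a)\mid a\in\cA_k,\ j_T(a)>0\}.
$$
When $T$ is trivial we have $w_k=1$, and $F_k^\infty$ is the usual Chow weight of $X\subset\P(V_k^*)$. Our main theorem is the following.

\begin{theorem}\label{thm:A}
Let $(X,L)$ be any polarized manifold and let $(w_k)$ be admissible. Then
$$
\lim_{k\to\infty}\delta_k=\delta.
$$
For each $\gamma<\delta$ there are $C$ and $k_0$ such that
\begin{equation}\label{eq:coercive}
F_k(H)\geq\gamma\,j_T(a_H)-C\qquad\text{for all }k\geq k_0\text{ and all }H\in\cB_k^T.
\end{equation}
Moreover, the following are equivalent:
\begin{enumerate}
\item[(i)] $2\pi c_1(L)$ contains an extremal metric;
\item[(ii)] $\limsup_k\delta_k>0$;
\item[(iii)] for infinitely many $k$ there is a $w_k$-balanced metric $\phi_k$, and $J_T(\phi_k)$ is bounded.
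\end{enumerate}
If they hold, $w_k$-balanced metrics exist for all large $k$, and suitable translates of them converge in Darvas' distance $d_1$ to any given extremal potential in $\cH^T$.
\end{theorem}

\noindent The analytic core of the proof is a compactness theorem, which needs no stability hypothesis. Let $\cE^{1,T}$ be the completion of $(\cH^T,d_1)$.

\begin{theorem}\label{thm:B}
Let $(w_k)$ be admissible, and let $H_k\in\cB_k^T$ be given for infinitely many $k$. Assume that $F_k(H_k)$ is bounded above and that $\FS_k(H_k)$ is $d_1$-bounded. Then the sequence $\FS_k(H_k)$ is relatively compact in $\cE^{1,T}$. If it converges to $\phi$, then
$$
\Mr(\phi)\leq\liminf_k F_k(H_k).
$$
Conversely, every $\phi\in\cE^{1,T}$ is the limit of a sequence $\FS_k(H_k)$ with $F_k(H_k)\to\Mr(\phi)$.
\end{theorem}

\begin{remark}
For the weights of \cite{ST}, balanced metrics are unique up to translation and the convergence is smooth \cite[Theorem 1.1 and Section 5.4]{ST}. We do not reprove the smooth convergence. Combined with it, Theorem \ref{thm:A} gives a dichotomy for any sequence of $T$-invariant $\sigma_k$-balanced metrics with $k\to\infty$: either it converges smoothly modulo $T^c$ to an extremal metric, or $J_T$ tends to infinity along it.
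\end{remark}

We give two applications. The first is that the weights need only be known up to an error of order $1/k$.

\begin{corollary}\label{cor:C}
Assume that $2\pi c_1(L)$ contains an extremal metric. If the weights $w_k$ satisfy \eqref{eq:A1} and $\limsup_k\|2k(1-w_k)-\ell_{ex}^{(k)}\|_{op}<\delta/2$, then $w_k$-balanced metrics exist for all large $k$.
\end{corollary}

\noindent The second is that the plain converse of the theorems of Donaldson and Sano--Tipler is false.

\begin{corollary}\label{cor:D}
There is a smooth polarized surface $(X,L)$ without holomorphic vector fields such that $(X,L^k)$ is Chow stable, and so has a balanced metric, for all large $k$, while $2\pi c_1(L)$ contains no extremal metric.
\end{corollary}

Let us place these statements among earlier works. The link between balanced metrics and Chow stability is due to Zhang \cite{Zh}. Donaldson \cite{Don01} observed that a $C^\infty$ limit of balanced metrics is cscK; condition (iii) replaces smooth convergence by a bound on one number. For extremal metrics, results close to that of \cite{ST} were obtained by Seyyedali \cite{Sey}, Mabuchi \cite{Mab} and Hashimoto \cite{Has}. All of them perturb an approximate solution of high order. The convergence of the balancing energy at a fixed smooth potential goes back to \cite{Don05}, and that of its Hessian to Fine \cite{Fine}. Yao \cite{Yao} studies a related problem for optimal destabilizers. For the Ding functional, the counterparts of our results are known, by \cite{BBGZ,BlJ,RTZ}. To our knowledge, no positive lower bound for $\delta_k$ independent of $k$ was known for general cscK manifolds.

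Extremal metrics have recently been characterized by $\widehat{\mathrm K}$-stability (Boucksom--Jonsson \cite{BJ}) and by uniform K-stability (Trusiani \cite{Tru}), following Li \cite{Li}. Darvas and Zhang \cite{DZ} gave a criterion for cscK metrics through another quantization of the Mabuchi energy. K-stability concerns the limit of Chow weights along a fixed degeneration. We use \cite{Li,BJ,Tru} for the inequality $\limsup\delta_k\leq\delta$. The new content of Theorem \ref{thm:A} is the opposite inequality, in which the degeneration varies freely with $k$, together with \eqref{eq:coercive} and the criterion (iii).

The idea of the proof is the following. Given an arbitrary $H\in\cB_k^T$, we look for a smooth $\psi$ such that $\Hilb_k(\psi)$ is close to $H$. Writing $H=\Hilb_k(\psi)[a]$, we ask that the scalar curvature of $\psi$, twisted as in Chen's continuity path, be a large negative multiple of the symbol of $\mathrm{sign}(a)$, suitably deconvolved. This is a fixed point problem with a bounded right-hand side, so the estimates of Chen and Cheng \cite{CC} control $\psi$ in $C^{3,1/2}$. That much regularity suffices to compute the Bergman function to order $1/k$. The computation shows that the balancing energy grows steeply from $\Hilb_k(\psi)$ towards $H$. By convexity, the two points must be close.

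\subsection{Plan of the paper}
Section \ref{sec:setup} fixes conventions and lists the known results that we use. Section \ref{sec:energy} contains the elementary properties of the weights and of $F_k$. Section \ref{sec:bergman} treats Bergman functions of metrics with bounded scalar curvature. The theorems are proved in Section \ref{sec:proof} and the corollaries in Section \ref{sec:cor}.

\section{Setup}\label{sec:setup}

We write $\Delta_\phi=\tr_{\om_\phi}\ddb$ and $S(\phi)=\tr_{\om_\phi}\Ric(\om_\phi)$, and $\uS$ denotes the mean of $S(\phi)$. The level $k$ is always large.

\subsection{Extremal vector field and energy functionals}
The action of $\Aff$ is normalized so that $\ell$ acts on $\cB_k^T$ by $H\mapsto H[\ell^{(k)}]$. The maps $\Hilb_k$ and $\FS_k$ are equivariant. The moment map of $\om_\phi$ is given by $\ell(m_\phi)=\frac{d}{dt}|_{t=0}(t\ell)\cdot\phi$, and the measure $(m_\phi)_*\mu_\phi$ does not depend on $\phi$. The function $\ell_{ex}$ is defined, also independently of $\phi$, by
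$$
\int_X\ell(m_\phi)\big(S(\phi)-\uS-\ell_{ex}(m_\phi)\big)d\mu_\phi=0\qquad(\ell\in\Aff).
$$
Fix $\beta>0$ such that $\chi=\Ric(\om)+\beta\om>0$, and put $q_\phi=\tr_{\om_\phi}\chi-\underline\chi$ with $\underline\chi=\uS+n\beta$. The functionals $E$, $M$, $E_{ex}$, $J_\chi$ vanish at $0$ and have the respective differentials
$$
\mu_\phi,\qquad(\uS-S(\phi))\mu_\phi,\qquad\ell_{ex}(m_\phi)\mu_\phi,\qquad q_\phi\mu_\phi.
$$
The functional $\Mr=M+E_{ex}$ is $\Aff$-invariant. We also need $G=M+J_\chi$. By the Chen--Tian formula,
\begin{equation}\label{eq:G}
G(\phi)=\int_X\log\frac{\mu_\phi}{\mu_0}\,d\mu_\phi+\beta\Big(E(\phi)-\int_X\phi\,d\mu_\phi\Big),
\end{equation}
and both terms are nonnegative. The differential of $G$ is $-S^\chi(\phi)\mu_\phi$, where
\begin{equation}\label{eq:Schi}
S^\chi(\phi)=S(\phi)-\uS-q_\phi=-\Delta_\phi\Big(\log\frac{\mu_\phi}{\mu_0}-\beta\phi\Big).
\end{equation}

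We use the following facts about $\cE^{1,T}$.
\begin{enumerate}
\item[(P1)] The functionals $E,E_{ex},J_\chi,J,J_T$ extend continuously and are bounded on bounded sets. The group $\Aff$ acts by isometries. A set is bounded if and only if $\sup_X$ and $E$ are bounded on it. If $u\leq v$, then $d_1(u,v)=E(v)-E(u)$. See \cite{Dar,BDL,He}.
\item[(P2)] The functionals $M$ and $\Mr$ extend as lower semicontinuous, geodesically convex functionals. Their sublevel sets meet closed balls in compact sets. Each $\phi\in\cE^{1,T}$ is a limit of elements of $\cH^T$ along which $\Mr$ converges to $\Mr(\phi)$. See \cite{BB,BBEGZ,BDL}.
\item[(P3)] Minimizers of $\Mr$ on $\cE^{1,T}$ are the same as smooth extremal potentials, and they are unique modulo $\Aff$. The class $2\pi c_1(L)$ contains an extremal metric if and only if $\delta>0$. See \cite{BB,CC,He,AJL,BJ}.
\end{enumerate}

\subsection{Quantization}
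For a fixed $\psi\in\cH^T$, the Bergman function has the expansion
\begin{equation}\label{eq:TYZ}
\rho_k(\psi):=e^{k(\FS_k\circ\Hilb_k(\psi)-\psi)}=1+\frac{S(\psi)-\uS}{2k}+O(k^{-2})
\end{equation}
in every $C^r$. The Toeplitz operators $T_\psi(f)$ of smooth functions satisfy
\begin{equation}\label{eq:szego}
\tau(T_\psi(f))=\int_Xf\rho_k(\psi)\,d\mu_\psi,\qquad\tau(T_\psi(f)T_\psi(g))\to\int_Xfg\,d\mu_\psi.
\end{equation}
Both statements are uniform in smooth compact families \cite{MM}.

The curves $t\mapsto H[ta]$ are the geodesics of $\cB_k^T$, and $d_k(H,H[a])=\tau|a|$ is a distance. We write $D_Hf(a)$ for the derivative of a function $f$ along such a curve at $t=0$. If $(s_i)$ is an $H$-orthonormal eigenbasis of $a$, with eigenvalues $\lambda_i$, then $D_H\FS_k(a)$ is the \emph{symbol}
$$
\hat a=\frac{\sum_i\lambda_i|s_i|^2}{\sum_i|s_i|^2}.
$$
The curve $\FS_k(H[ta])$ is a subgeodesic. Hence $E$ and $J_\chi+\underline\chi E$ are convex along it, the latter because $\chi>0$.

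An element $a\in\cA_k$ defines a filtration: $\cF^tV_k$ is the sum of its eigenspaces with eigenvalue at least $t$. Let $\cF^tV_{km}$ be the span of the products $\cF^{t_1}V_k\cdots\cF^{t_m}V_k$ with $\sum t_i\geq mt$, and put $v_a(t)=\lim_m\dim\cF^tV_{km}/N_{km}$. Then \cite{Mum,Zh,BHJ}
\begin{equation}\label{eq:slope}
\lim_{t\to\infty}t^{-1}E(\FS_k(H_k^0[ta]))=-\int_\R t\,dv_a(t).
\end{equation}
In particular $F_k^\infty$ and $\delta_k$ are algebraic quantities, once $w_k$ is given.

\section{A variational description of relatively balanced metrics}\label{sec:energy}

\subsection{Admissible weights}
Put $\theta_k=2k(1-w_k)$ and
$$
Z_k(H)=2k\big(E(\FS_k(H))-\tau(a_H)\big),\qquad\text{so that}\qquad F_k(H)=Z_k(H)+\tau(\theta_ka_H).
$$
If $\theta$ is scalar on each weight space, then $\tau(\theta a_H)$ is a combination of logarithms of determinants of blocks of $H$. Therefore
\begin{equation}\label{eq:cocycle}
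\tau(\theta a_{H[a]})=\tau(\theta a_H)+\tau(\theta a).
\end{equation}
So $Z_k$ and $F_k$ are geodesically convex, and
$$
D_HF_k(a)=2k\Big(\int_X\hat a\,d\mu_{\FS_k(H)}-\tau(w_ka)\Big).
$$
This identifies the minimizers of $F_k$ with the $w_k$-balanced points. Taking $a=\ell^{(k)}$, we see that \eqref{eq:A1} means that $F_k$ is $\Aff$-invariant, and that it holds whenever a minimizer exists.

\begin{lemma}\label{lem:weights}
Let $f$ be smooth near $0$, with $f(0)=f'(0)=1$. There are $\ell_k\to\ell_{ex}$ such that $w_k=f(-\ell_k^{(k)}/2k)$ is admissible. For $f=\exp$, the $w_k$-balanced metrics are exactly the $\phi\in\cH^T$ with $\FS_k\circ\Hilb_k(\phi)\in\Aff\cdot\phi$, that is, the $T$-invariant $\sigma_k$-balanced metrics of \cite{ST}.
\end{lemma}

\begin{proof}
Differentiating the equivariance of $\Hilb_k$ gives
\begin{equation}\label{eq:tuynman}
\ell^{(k)}=T_\psi\big(\ell(m_\psi)-k^{-1}\Delta_\psi\ell(m_\psi)\big).
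\end{equation}
Write $\langle\ell,\ell'\rangle=\int\ell(m_0)\ell'(m_0)d\mu_0$. By \eqref{eq:TYZ} and \eqref{eq:szego},
\begin{equation}\label{eq:RR}
\tau(\ell^{(k)})=\langle\ell,1\rangle+\frac1{2k}\langle\ell,\ell_{ex}\rangle+O(k^{-2}).
\end{equation}
So \eqref{eq:A1} reads $\tau(\theta_k\ell^{(k)})=\langle\ell,\ell_{ex}\rangle+O(1/k)$, with a right-hand side independent of $\ell_k$. As a function of $\ell_k$, the left-hand side converges in $C^1_{loc}$ to the nondegenerate pairing $\langle\ell,\ell_k\rangle$. The inverse function theorem gives the first claim.

The equation $\FS_k\circ\Hilb_k(\phi)=\ell\cdot\phi$ says that $H=\Hilb_k(\phi)[-\ell^{(k)}]$ has $\FS_k(H)=\phi$. Equivalently, $\phi$ is balanced for the weight $\exp(-k\ell^{(k)})$. At most one weight of this form satisfies \eqref{eq:A1}, because $\ell\mapsto\tau(\exp\ell^{(k)})-\langle\ell,1\rangle$ is strictly convex.
\end{proof}

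From now on $(w_k)$ is admissible. Thus $\|\theta_k\|_{op}$ is bounded and $\tau(\theta_k)=0$.

\subsection{First estimates}

\begin{definition}
A \emph{bounded family} is a set $\cK\subset\cH^T$ whose elements satisfy
$$
\|\psi\|_{C^{3,1/2}}\leq A,\qquad\om_\psi\geq A^{-1}\om,\qquad|S(\psi)|\leq A
$$
for one constant $A$.
\end{definition}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] For $\psi\in\cH^T$ we have $Z_k(\Hilb_k(\psi))\to M(\psi)$ and $F_k(\Hilb_k(\psi))\to\Mr(\psi)$.
\item[(b)] Let $\cK$ be a bounded family. There is $C$ such that, uniformly in $\psi\in\cK$ and $H\in\cB_k^T$,
\begin{gather*}
Z_k(H)\geq M(\psi)-Cd_k(\Hilb_k(\psi),H)-o(1),\\
\tau(\theta_ka_{\Hilb_k(\psi)})=E_{ex}(\psi)+o(1).
\end{gather*}
\item[(c)] If $\tau|a_H|$, $\tau|a_{H'}|$, $Z_k(H)$ and $Z_k(H')$ are at most $R$, then
$$
d_1(\FS_k(H),\FS_k(H'))\leq d_k(H,H')+C_R/k.
$$
\item[(d)] Uniformly in $H$, we have $\sup_X\FS_k(H)=\lambda_{\max}(a_H)+o(1)$, and hence
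$$
j(a_H)=J(\FS_k(H))+Z_k(H)/2k+o(1).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $\theta$ scalar on weight spaces,
$$
\frac d{dt}\tau(\theta a_{\Hilb_k(t\psi)})=\tau\big(\theta\,T_{t\psi}(\psi-k^{-1}\Delta_{t\psi}\psi)\big).
$$
For $\theta=1$, \eqref{eq:TYZ} gives $\tau(a_{\Hilb_k(\psi)})=E(\psi)-M(\psi)/2k+O(k^{-2})$. Since $\FS_k\circ\Hilb_k(\psi)=\psi+O(k^{-2})$, the first limit follows. For $\theta=\theta_k$, we get $\tau(\theta_ka_{\Hilb_k(\psi)})\to E_{ex}(\psi)$ from \eqref{eq:A2}, \eqref{eq:tuynman} and \eqref{eq:szego}.

(b) First fix $\psi$. Put $\phi=\FS_k\circ\Hilb_k(\psi)$ and $H=\Hilb_k(\psi)[a]$. In an orthonormal eigenbasis of $a$,
$$
D_{\Hilb_k(\psi)}Z_k(a)=\frac1{N_k}\sum_i\lambda_i\int_X|s_i|^2e^{-k\psi}\,2k\Big(\frac{\mu_\phi}{\rho_k(\psi)\mu_\psi}-1\Big)d\mu_\psi.
$$
The factor $2k(\cdots)$ tends uniformly to $\uS-S(\psi)$. Convexity and (a) give the first claim for this $\psi$, with $C=\|S(\psi)-\uS\|_\infty+1$. This constant is bounded on $\cK$. Next, $\cK$ is totally bounded in $C^2$, and $M$ and $E_{ex}$ are uniformly $C^2$-continuous on it. Also $d_k(\Hilb_k(\psi),\Hilb_k(\psi'))\leq\|\psi-\psi'\|_\infty+O(1/k)$ on $\cK$. Both claims therefore pass from finite nets in $\cK$ to all of $\cK$.

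(c) Write $H'=H[a]$ and $H''=H[\min(a,0)]$. Then $\FS_k(H'')$ lies below $\FS_k(H)$ and $\FS_k(H')$. By (P1) and \eqref{eq:cocycle},
$$
d_1(\FS_k(H),\FS_k(H'))\leq\tau|a|+\frac{Z_k(H)+Z_k(H')-2Z_k(H'')}{2k}.
$$
Part (b) with $\cK=\{0\}$ bounds $Z_k(H'')$ from below.

(d) We have $\FS_k(H)\leq\lambda_{\max}(a_H)+k^{-1}\log\rho_k(0)$. A section of $H_k^0$-norm one has $\sup|s|\geq1$, so $\sup\FS_k(H)\geq\lambda_{\max}(a_H)-k^{-1}\log N_k$.
\end{proof}

We will also use the elementary inequality $\tau|a-\tau(a)|\leq2j(a)$.

\section{Bergman functions under a scalar curvature bound}\label{sec:bergman}

In this section $\psi$ ranges over a bounded family $\cK$. Error terms are uniform in $\psi$ and in the point of $X$, and the statements hold for $k\geq k_0(\cK)$. The letter $c_n$ is reserved for constants that depend \emph{only on $n$}.

Consider the probability measures
$$
\nu_\phi=\Big(1+\frac{q_\phi}{2k}\Big)\mu_\phi=\frac1{\int\om^n}\Big(\big(1-\frac{\underline\chi}{2k}\big)\om_\phi^n+\frac n{2k}\chi\wedge\om_\phi^{n-1}\Big).
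$$
Define $\Hilb_k^\chi$ and $\rho_k^\chi$ as $\Hilb_k$ and $\rho_k$, with $\nu_\phi$ in place of $\mu_\phi$. The function $G_k=Z_k+J_\chi\circ\FS_k$ is geodesically convex once $2k\geq\underline\chi$, and
\begin{equation}\label{eq:DG}
D_HG_k(a)=2k\Big(\int_X\hat a\,d\nu_{\FS_k(H)}-\tau(a)\Big).
\end{equation}

\subsection{The first order term}
At each $x\in X$ there are holomorphic coordinates $z$, on a ball of uniform size, and a frame of $L$ in which $h_0e^{-\psi}=e^{-\Phi}$, such that $\Phi-|z|^2$ is bounded in $C^{3,1/2}$ and has zero $3$-jet at $0$. Put
$$
\zeta=\sqrt k\,z,\quad u(\zeta)=k\Phi(z)-|\zeta|^2,\quad D=\{|\zeta|\leq2\log k\},\quad D'=\{|\zeta|\leq\log k\}.
$$
Then $|\nabla^ju|\leq Ck^{-3/4}|\zeta|^{7/2-j}$ for $j\leq3$, and so
\begin{equation}\label{eq:u}
\|u\|_{C^3(D)}\leq k^{-2/3}.
\end{equation}
We view functions near $x$ as functions of $\zeta$. On $\C^n$ let
$$
\Delta=\sum_i\partial_{\zeta_i}\partial_{\bar\zeta_i},\qquad\Gamma_t(\zeta)=(\pi t)^{-n}e^{-|\zeta|^2/t},\qquad\Lambda=2\int_0^1t\,\Gamma_t\,dt.
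$$
Thus $\partial_t\Gamma_t=\Delta\Gamma_t$, and $\Lambda$ is a probability density. It belongs to $W^{2,1}$, since $\|\nabla^j\Gamma_t\|_{L^1}\leq Ct^{-j/2}$.

The expansion \eqref{eq:TYZ} is not uniform on $\cK$, because $S(\psi)$ may oscillate at the scale $k^{-1/2}$. The next lemma replaces it. Its proof uses the peak section method of Tian \cite{Tian}.

\begin{lemma}\label{lem:bergman}
We have $\displaystyle 2k\big(\rho_k^\chi(\psi)(x)-1\big)=\int_{D'}\Lambda\,S^\chi(\psi)\,d\zeta+o(1)$.
\end{lemma}

\begin{proof}
Let $g_{i\bar j}=\delta_{ij}+u_{i\bar j}$, $p=\log\det g$ and $f=p-u$. By Riemann--Roch, $N_k=\frac{k^n\int\om^n}{(2\pi)^nn!}(1+\uS/2k+O(k^{-2}))$. The functions $q_\psi$ are uniformly Lipschitz. So a section $s$ with local expression $h(\zeta)$ satisfies
\begin{equation}\label{eq:local}
N_k\int_D|s|^2e^{-k\psi}d\nu_\psi=\Big(1+\frac{\uS+q_\psi(x)}{2k}+o(k^{-1})\Big)\int_D|h|^2e^f\,\Gamma_1\,d\zeta.
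\end{equation}
The number $\rho_k^\chi(\psi)(x)^{-1}$ is the minimum of $N_k\Hilb_k^\chi(\psi)(s,s)$ over sections with $h(0)=1$. If $h=1+h_1$ with $h_1(0)=0$, then $\int_Dh_1\Gamma_1=0$. Completing a square gives
$$
\int_D|h|^2e^f\Gamma_1\geq\int_De^f\Gamma_1-\int_D(e^f-1)^2e^{-f}\Gamma_1=\int_De^f\Gamma_1-O(k^{-4/3}).
$$
For the opposite bound, take a cutoff $\kappa$ supported in $D$, equal to $1$ on $D'$, with bounded derivatives. View it as a section of $L^k$. The $L^2$ norm of $\bar\partial\kappa$ is $O(k^{-\infty})$. H\"ormander's estimate applies with the fixed volume form $\mu_0$, since $k\om_\psi+\Ric(\om)\geq\om$. It corrects $\kappa$ to a holomorphic section, by a term which is $O(k^{-\infty})$ in $L^2$ and hence at $x$. As $e^f=1+\Delta u-u+O(k^{-4/3})$, we obtain
\begin{equation}\label{eq:rhoinv}
\rho_k^\chi(\psi)(x)^{-1}=1+\frac{\uS+q_\psi(x)}{2k}+\int_{\C^n}(\Delta U-U)\Gamma_1+o(k^{-1}),\qquad U=\kappa u.
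\end{equation}

Put $y(t)=\int U\Gamma_t$, so that $y(0)=0$. The integral in \eqref{eq:rhoinv} equals
$$
y'(1)-y(1)=\int_0^1t\,y''(t)\,dt=\frac12\int\Lambda\,\Delta^2U=\frac12\int\kappa\Lambda\,\Delta^2u+O(k^{-\infty}).
$$
In the coordinates $\zeta$ we have $S(\psi)/k=-g^{i\bar j}p_{i\bar j}$. Hence
$$
\Delta^2u+\frac{S(\psi)}k=\Delta(\Delta u-p)+\partial_i\big((\delta_{ij}-g^{i\bar j})p_{\bar j}\big)+(\partial_ig^{i\bar j})\,p_{\bar j}.
$$
By \eqref{eq:u}, each of $\Delta u-p$, $(\delta_{ij}-g^{i\bar j})p_{\bar j}$ and $(\partial_ig^{i\bar j})p_{\bar j}$ is $O(k^{-4/3})$ on $D$. Since $\kappa\Lambda$ is bounded in $W^{2,1}$, integration by parts gives
$$
\int\kappa\Lambda\,\Delta^2u=-\frac1k\int\kappa\Lambda\,S(\psi)+O(k^{-4/3}).
$$
Insert this in \eqref{eq:rhoinv}, and use $\int_{D'}\Lambda\,(\uS+q_\psi)=\uS+q_\psi(x)+o(1)$.
\end{proof}

\subsection{Control of the derivative of $G_k$}

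\begin{lemma}\label{lem:derivative}
Let $B$ be $\Hilb_k^\chi(\psi)$-self-adjoint and commute with $T$, with $\|B\|_{op}\leq k$. Put
$$
H=\Hilb_k^\chi(\psi)\big((1+B/2k)^{-1}\cdot,\cdot\big),\qquad\phi=\FS_k(H).
$$
\begin{enumerate}
\item[(a)] We have $\om_\phi\leq c_n\om_\psi$.
\item[(b)] Write $e^{k(\phi-\psi)}=1+r/2k$ and assume $\|r\|_\infty\leq k$. If $a$ is self-adjoint and commutes with $B$ and $T$, then
$$
|D_HG_k(a)-\tau(aB)|\leq c_n\|r\|_\infty\,\tau|a|.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:local} and Cauchy's estimate, $|dh(0)|^2\leq c_nN_kH(s,s)$ for every section. For an $H$-orthonormal basis this gives $\sum|dh_i(0)|^2\leq c_nN_k$. Also $\sum|h_i(0)|^2\geq N_k/4$ by Lemma \ref{lem:bergman}. At $x$ we conclude that
$$
k\om_\phi=\ddb\log\sum_j|h_j|^2\leq\frac{\sum_j i\,dh_j\wedge d\bar h_j}{\sum_j|h_j|^2}\leq c_nk\om_\psi.
$$

(b) Take an $H$-orthonormal basis $(s_i)$ in which $a$ and $B$ are diagonal, with entries $\lambda_i$ and $B_i$. Put $f_i=|s_i|^2e^{-k\phi}$. By \eqref{eq:DG},
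$$
D_HG_k(a)=\frac1{N_k}\sum_i\lambda_i\,2k\Big(\int_Xf_i\,d\nu_\phi-1\Big).
$$
The definition of $H$ gives $\int f_i(1+r/2k)\,d\nu_\psi=1+B_i/2k$. Therefore
$$
\int_Xf_i\,d\nu_\psi\leq3,\qquad\Big|2k\Big(\int_Xf_i\,d\nu_\psi-1\Big)-B_i\Big|\leq3\|r\|_\infty.
$$
It remains to replace $\nu_\psi$ by $\nu_\phi$. We have $\nu_\phi-\nu_\psi=\ddb(\phi-\psi)\wedge\Omega$, where $\Omega$ is a closed positive form, a combination of products of $\om_\phi$, $\om_\psi$ and $\chi$. By (a), $\om_\phi\wedge\Omega\leq c_n\nu_\psi$. Since $s_i$ is holomorphic, $\ddb f_i\geq-kf_i\om_\phi$. The measure $\ddb f_i\wedge\Omega$ has total mass zero, so its total variation is at most $2k\int f_i\,\om_\phi\wedge\Omega\leq c_nk$. Finally $|\phi-\psi|\leq\|r\|_\infty/k^2$, and so
$$
\Big|\int_Xf_i\,(d\nu_\phi-d\nu_\psi)\Big|=\Big|\int_X(\phi-\psi)\,\ddb f_i\wedge\Omega\Big|\leq c_n\|r\|_\infty/k.
$$
\end{proof}

\subsection{Inversion of the kernel $\Lambda$}
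Let $d_\psi$ and $dv_\psi$ be the distance and the volume of the Riemannian metric $\sum\Phi_{i\bar j}dz_id\bar z_j$. For a real radial function $\Theta\in C_c^\infty(\C^n)$ put
$$
(\Theta_\psi f)(y)=k^n\int_X\Theta\big(\sqrt k\,d_\psi(y,y')\big)f(y')\,dv_\psi(y'),\qquad Q_\psi=\exp(k^{-2}\Delta_0)\circ\Theta_\psi.
$$
The heat operator of $\om$ serves only to make $Q_\psi f$ smooth. These operators preserve $T$-invariance. They are also defined for potentials of class $C^{3,1/2}$. If $\|\psi\|_{C^{3,1/2}}\leq A$ and $\om_\psi\geq A^{-1}\om$, then \eqref{eq:u} still holds, and for $k\geq k_0(A,\Theta)$ we get
\begin{equation}\label{eq:Q}
\|Q_\psi f\|_\infty\leq(\|\Theta\|_{L^1}+1)\|f\|_\infty.
\end{equation}

\begin{lemma}\label{lem:deconv}
For each $\ep>0$ there is $\Theta$, depending only on $n$ and $\ep$, with the following property. Let $b$ be $\Hilb_k^\chi(\psi)$-self-adjoint with $\|b\|_{op}\leq1$, and let $\hat b$ be its symbol for this inner product. Then
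$$
\Big|\int_{D'}\Lambda\,Q_\psi\hat b\;d\zeta-\hat b(x)\Big|\leq\ep+o(1).
$$
\end{lemma}

\begin{proof}
The symbol $\hat b$ is the pull-back of the function $\langle bZ,Z\rangle/|Z|^2$ on projective space, which is bounded by $1$ and has a universally bounded gradient. Lemma \ref{lem:derivative}(a) with $B=0$ gives $|\hat b(\zeta)-\hat b(0)|\leq c_n|\zeta|$ on $D$.

Choose a real radial Schwartz function $\eta$ with integral $1$ and compactly supported Fourier transform. After a dilation, $c_n\int|\zeta||\eta|\leq\ep/2$. The Fourier transform of $\Lambda$ is $2\int_0^1te^{-t|\xi|^2/4}dt$, which is smooth and positive. So $\eta=\Lambda*\Theta_0$ for a real radial Schwartz function $\Theta_0$. Let $\Theta$ be a cutoff of $\Theta_0$ with $\|\Theta-\Theta_0\|_{L^1}\leq\ep/2$.

The function $\Theta_\psi\hat b$ is $C\sqrt k$-Lipschitz, so $Q_\psi\hat b-\Theta_\psi\hat b=O(k^{-1/2})$. By \eqref{eq:u}, on $D'$ it differs by $o(1)$ from the Euclidean convolution $\Theta*(1_D\hat b)$. The integral in the statement is therefore $\int_D(\Lambda*\Theta)\hat b+o(1)$, and the choices above give the bound.
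\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proof}

The nonlinear input is the a priori estimate of Chen and Cheng. We state the case that we need.

\begin{theorem}[{\cite[Part I]{CC}}]\label{thm:CC}
Let $\psi$ be a smooth K\"ahler potential with
$$
\int_X\psi\,d\mu_0=0,\qquad|S(\psi)-\tr_{\om_\psi}\chi|\leq C_0,\qquad\int_X\log\frac{\mu_\psi}{\mu_0}\,d\mu_\psi\leq C_1.
$$
Then $\om_\psi>A^{-1}\om$ and $\|\psi\|_{C^{3,1/2}}<A$, where $A>1$ depends only on $X,\om,\chi,C_0,C_1$.
\end{theorem}

\noindent Indeed, their estimate bounds $\log(\mu_\psi/\mu_0)$ in $W^{2,p}$ and $\psi$ in $W^{4,p}$ for every finite $p$.

\subsection{Construction of comparison metrics}

\begin{proposition}\label{prop:key}
Given $R,K>0$, there is a bounded family $\cK$ with the following property. Let $k$ be large, and let $H_*\in\cB_k^T$ be such that $\tau|a_{H_*}|$, $Z_k(H_*)$ and $G_k(H_*)$ are at most $R$. Then there is $\psi\in\cK$ with
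\begin{align}
G(\psi)+\tfrac K2\,d_k(\Hilb_k(\psi),H_*)&\leq G_k(H_*)+o(1),\label{eq:key1}\\
d_1(\psi,\FS_k(H_*))&\leq d_k(\Hilb_k(\psi),H_*)+o(1).\label{eq:key2}
\end{align}
The lower bound on $k$ and the terms $o(1)$ are independent of $H_*$.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of constants.} Let $c_n$ be the constant of Lemma \ref{lem:derivative}(b). Put $\ep=1/(2c_n)$ and take $\Theta$ from Lemma \ref{lem:deconv}. Let $A$ be given by Theorem \ref{thm:CC} for
$$
C_0=n\beta+2K(\|\Theta\|_{L^1}+1),\qquad C_1=R+1.
$$
In the Banach space of $T$-invariant $C^{3,1/2}$ functions with $\int\psi\,d\mu_0=0$, consider the open set
$$
\cU=\{\psi\mid\|\psi\|_{C^{3,1/2}}<A,\ \om_\psi>A^{-1}\om,\ G(\psi)<R+1\}.
$$
It contains $0$. All these choices precede that of $k$.

\emph{Step 2: the equation.} For $\psi\in\overline\cU$ write
$$
H_*=\Hilb_k^\chi(\psi+c)[a],\qquad c\in\R,\quad\tau(a)=0.
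$$
By the triangle inequality, $|c|$ and $\tau|a|$ are bounded independently of $k$, $\psi$ and $H_*$. Put
$$
b=a\,(|a|+k^{-1})^{-1},\qquad g=KQ_\psi\hat b,\qquad\underline g=\int_Xg\,d\mu_\psi.
$$
Then $\|b\|_{op}\leq1$ and $\tau(ab)\geq\tau|a|-1/k$. For $t\in[0,1]$ we consider
\begin{equation}\label{eq:path}
S^\chi(\psi)=-t(g-\underline g).
\end{equation}
To write this as a fixed point problem, let $h$ solve $\Delta_\psi h=g-\underline g$ with $\int h\,d\mu_0=0$. Let $\psi'$ be the unique solution of the Aubin--Yau equation $\mu_{\psi'}=e^{\beta\psi'+th}\mu_0$, and put $\Psi_t(\psi)=\psi'-\int\psi'd\mu_0$.

For fixed $k$, the map $\psi\mapsto g$ is continuous and bounded from $\overline\cU$ to every $C^r$. By Schauder theory, $\psi\mapsto h$ is continuous and bounded into $C^{3,1/2}$. By \cite{Au,Yau}, $\psi'$ is bounded in $C^{5,1/2}$, and by uniqueness it is $T$-invariant and depends continuously on $(t,h)$ in $C^{3,1/2}$. So $\Psi$ is a compact homotopy, with $\Psi_0\equiv0$. By \eqref{eq:Schi}, a fixed point of $\Psi_t$ solves \eqref{eq:path}. It is smooth by elliptic regularity.

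By \eqref{eq:Q}, a fixed point in $\overline\cU$ has $|S(\psi)-\tr_{\om_\psi}\chi|\leq C_0$. By \eqref{eq:G}, its entropy is at most $R+1$. Theorem \ref{thm:CC} shows that it satisfies the first two inequalities defining $\cU$ strictly. Moreover, all the corresponding potentials $\psi+c$ lie in one bounded family $\cK$, independent of $k$, $t$ and $H_*$.

\emph{Step 3: the estimate for a fixed point.} Consider a fixed point of $\Psi_t$ in $\overline\cU$, and rename $\psi+c$ as $\psi$. Put $B=t(Kb-\underline g)$. Its norm is bounded independently of $k$. Define $H$, $\phi$ and $r$ as in Lemma \ref{lem:derivative}. Then
$$
1+r/2k=\rho_k^\chi(\psi)\,(1+\hat B/2k).
$$
Lemma \ref{lem:bergman} and \eqref{eq:path} give
$$
r(x)=tK\Big(\hat b(x)-\int_{D'}\Lambda\,Q_\psi\hat b\Big)+o(1).
$$
So $\|r\|_\infty\leq tK\ep+o(1)$ by Lemma \ref{lem:deconv}. In particular $\phi=\psi+O(k^{-2})$.

Since $B$ commutes with $a$, we have $H_*=H[a']$ with
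$$
a'=a-k^{-1}\log(1+B/2k)=a+O(k^{-2}).
$$
We use convexity, Lemma \ref{lem:derivative}(b), the equality $\tau(a)=0$ and the bound on $\tau|a|$ to get
\begin{equation}\label{eq:steep}
\begin{split}
G_k(H_*)-G_k(H)\geq D_HG_k(a')&\geq tK\tau(ab)-c_ntK\ep\,\tau|a|-o(1)\\
&\geq\tfrac{tK}2\,\tau|a|-o(1).
\end{split}
\end{equation}
Also $d_k(\Hilb_k(\psi),H)=O(k^{-2})$. Lemma \ref{lem:basic}(b) gives $Z_k(H)\geq M(\psi)-o(1)$. As $J_\chi$ is Lipschitz for the uniform norm, $G_k(H)\geq G(\psi)-o(1)$. Thus
\begin{equation}\label{eq:apriori}
G(\psi)+\tfrac{tK}2\,\tau|a|\leq G_k(H_*)+o(1).
\end{equation}

\emph{Step 4: conclusion.} For large $k$, \eqref{eq:apriori} gives $G(\psi)<R+1$. So no $\Psi_t$ has a fixed point on $\partial\cU$. By the homotopy invariance of the Leray--Schauder degree, $\Psi_1$ has a fixed point in $\cU$. For it, \eqref{eq:apriori} is \eqref{eq:key1}. By \eqref{eq:steep}, $Z_k(H)$ is bounded above. Lemma \ref{lem:basic}(c), applied to $H$ and $H_*$, then gives \eqref{eq:key2}.
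\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Put $\phi_k=\FS_k(H_k)$. By Lemma \ref{lem:basic}(d), $\lambda_{\max}(a_{H_k})$ is bounded. The number $\tau(w_ka_{H_k})=E(\phi_k)-F_k(H_k)/2k$ is bounded below, and $w_k\geq1/2$. Hence $\tau|a_{H_k}|$ is bounded. It follows that $Z_k(H_k)$ and $G_k(H_k)$ are bounded above. So Proposition \ref{prop:key} applies with a fixed $R$ and any $K$.

Let $\psi_{k,K}$ be the resulting potentials. Since $G\geq0$, for $k\geq k_0(K)$ we have
$$
d_k(\Hilb_k(\psi_{k,K}),H_k)\leq3R/K,\qquad d_1(\psi_{k,K},\phi_k)\leq3R/K.
$$
A bounded family is totally bounded for $d_1$. As $K$ is arbitrary, $(\phi_k)$ is totally bounded, hence relatively compact.

Suppose that $\phi_k\to\phi$, and pass to a subsequence realizing $\liminf F_k(H_k)$. By \eqref{eq:key1}, \eqref{eq:cocycle} and Lemma \ref{lem:basic}(b), for $k\geq k_1(K)$ we have
$$
\Mr(\psi_{k,K})+J_\chi(\psi_{k,K})\leq F_k(H_k)+J_\chi(\phi_k)+C/K,
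$$
with $C$ independent of $K$. Let $K\to\infty$, choosing $k=k(K)$ large enough. Then $\psi_{k,K}\to\phi$. The continuity of $J_\chi$ and the lower semicontinuity of $\Mr$ give the required inequality.

The last assertion follows from Lemma \ref{lem:basic}(a), (P2) and a diagonal argument. \qed

\subsection{Uniform coercivity}
We prove \eqref{eq:coercive}, which implies $\liminf\delta_k\geq\delta$. Take $\gamma<\gamma'<\delta$ and $C'$ such that $\Mr\geq\gamma'J_T-C'$ on $\cH^T$. By (P1) and (P2), the same holds on $\cE^{1,T}$. Write $F_k(a)$ for $F_k(H_k^0[a])$, and similarly for $Z_k$. We claim that for each $R$ and all $k\geq k_0(R)$,
\begin{equation}\label{eq:ball}
F_k(a)\geq\gamma'j_T(a)-C'-1\qquad\text{whenever }j_T(a)\leq R.
\end{equation}

Suppose that $a_k$ violates this for infinitely many $k$. By $\Aff$-invariance we may assume $\tau(a_k)=0$ and $j(a_k)=j_T(a_k)$. Then $\tau|a_k|\leq2R$. So $F_k(a_k)$ and $Z_k(a_k)$ are bounded, from below by Lemma \ref{lem:basic}(b). Hence $\FS_k(H_k^0[a_k])$ is $d_1$-bounded. By Theorem \ref{thm:B}, along a subsequence it converges to some $\phi$, while $j(a_k)\to r$ and
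$$
\Mr(\phi)\leq\gamma'r-C'-1.
$$
For fixed $\ell$, the sequence $Z_k(a_k+\ell^{(k)})$ is bounded. Lemma \ref{lem:basic}(d) gives $j(a_k+\ell^{(k)})\to J(\ell\cdot\phi)$. Thus $J(\ell\cdot\phi)\geq r=J(\phi)$ for all $\ell$, that is, $J_T(\phi)=r$. This contradicts the choice of $C'$ and proves \eqref{eq:ball}.

Now fix $R>0$ with $\gamma'R-C'-2\geq\gamma R$, and take $k$ so large that $|F_k(0)|\leq1$. If $j_T(a)=tR$ with $t\geq1$, convexity and \eqref{eq:ball} give
$$
F_k(a)\geq F_k(0)+t\big(F_k(a/t)-F_k(0)\big)\geq\gamma\,j_T(a)-1.
$$
Together with \eqref{eq:ball}, this is \eqref{eq:coercive}.

\subsection{The upper bound for the thresholds}
We use the non-Archimedean functionals of \cite{BHJ,Li,BJ}, through the following results.
\begin{enumerate}
\item[(N1)] A geodesic ray $(u_t)$ in $\cE^{1,T}$ of finite Mabuchi slope is the maximal ray of a $T^c$-invariant non-Archimedean potential $U$ of finite energy. The number $\Mr^\NA(U)$ is at most the slope of $\Mr(u_t)$. For $\ell\in\Aff$, the slope of $J((t\ell)\cdot u_t)$ is $J^\NA(U_\ell)$, where $U_\ell$ is the twist of $U$. See \cite{Li}, and \cite{BJ} for the term $E_{ex}$.
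\item[(N2)] Such a $U$ is a strong limit of $T^c$-equivariant normal ample test configurations whose entropies converge to that of $U$ \cite[Corollary A]{Tru}. The other terms of $\Mr^\NA$, and each $J^\NA((\cdot)_\ell)$, are strongly continuous \cite{Li,BJ}.
\end{enumerate}

Let $\gamma>\delta$. We first construct a ray, by the argument of \cite{BBJ,Li}. Choose $\phi_i\in\cH^T$ with
$$
\Mr(\phi_i)\leq\gamma J_T(\phi_i)-i,\qquad E(\phi_i)=0,\qquad t_i:=J(\phi_i)\leq J_T(\phi_i)+1.
$$
Then $t_i\to\infty$, since $\Mr$ is bounded below on bounded sets. Let $(u_t^i)_{0\leq t\leq t_i}$ be the geodesic from $0$ to $\phi_i$. Along it $E=0$, and $\sup(u^i_{t'}-u^i_t)=t'-t$ for $t'\geq t$. Hence $J(\ell\cdot u_t^i)\geq J(\ell\cdot\phi_i)-(t_i-t)\geq t-1$. By convexity, $\Mr(u_t^i)\leq\gamma t$ for large $i$. By (P2), a subsequence converges to a ray with
$$
\Mr(u_t)\leq\gamma t,\qquad J(u_t)=t,\qquad J_T(u_t)\geq t-1.
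$$
By (N1), $\Mr^\NA(U)\leq\gamma$ and $J_T^\NA(U):=\inf_\ell J^\NA(U_\ell)=1$.

The function $\ell\mapsto J^\NA(U_\ell)$ is convex, and proper modulo constants. If convex functions on a finite dimensional space converge pointwise to a proper one, their infima converge. So by (N2), for each $\gamma'>\gamma$ there is an equivariant test configuration with
$$
J_T^\NA>0,\qquad\Mr^\NA<\gamma'J_T^\NA.
$$
A normalized base change multiplies both invariants by the same factor. We may thus assume that the central fibre is reduced and that the polarization is an integral Weil divisor.

This test configuration filters the section ring multiplicatively. Let $a_k\in\cA_k$ define its filtration on $V_k$, with indices divided by $k$. The two-term Riemann--Roch formula on the normal total space, and the convergence of the weight measures \cite{BHJ}, give
\begin{gather*}
\tau(a_k)=E^\NA-M^\NA/2k+O(k^{-2}),\qquad\tau(\theta_ka_k)\to E_{ex}^\NA,\\
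j(a_k+\ell^{(k)})\to J^\NA((\cdot)_\ell).
\end{gather*}
As above, $j_T(a_k)\to J_T^\NA$. The filtration generated by $a_k$ is contained in that of the test configuration, so the slope \eqref{eq:slope} is at most $E^\NA$. Therefore $F_k^\infty(a_k)\leq\Mr^\NA+o(1)$, and $\limsup\delta_k\leq\gamma'$. This proves $\limsup\delta_k\leq\delta$.

\subsection{Completion of the proof of Theorem \ref{thm:A}}
We have shown that $\delta_k\to\delta$. By (P3), (i) and (ii) are equivalent.

Assume (i), and apply \eqref{eq:coercive} with some $\gamma>0$. Then $F_k$ is proper modulo $\Aff$, so it has a minimizer $H_k^0[a_k]$. Since $F_k(a_k)\leq F_k(0)\to0$, the numbers $j_T(a_k)$ are bounded. After a translation, $\tau(a_k)=0$ and $j(a_k)$ is bounded. As in the proof of \eqref{eq:ball}, the potentials $\FS_k(H_k^0[a_k])$ are then $d_1$-bounded. So (iii) holds, with all large $k$.

Assume (iii). After translations, the potentials $\phi_k=\FS_k(H_k)$ are $d_1$-bounded. For every $\psi\in\cH^T$,
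$$
F_k(H_k)\leq F_k(\Hilb_k(\psi))\to\Mr(\psi).
$$
By Theorem \ref{thm:B} and (P2), the sequence $(\phi_k)$ is relatively compact and its limit points minimize $\Mr$ on $\cE^{1,T}$. By (P3), they are extremal and lie in a single $\Aff$-orbit. This gives (i) and the last assertion. \qed

\section{Proofs of Corollaries \ref{cor:C} and \ref{cor:D}}\label{sec:cor}

\subsection{Perturbation of the weights}
Let $(w_k)$ be as in Corollary \ref{cor:C}, and let $(w_k')$ be admissible. The operator $2k(w_k-w_k')$ is trace-free by \eqref{eq:A1}, and its norm is eventually at most some $\ep<\delta/2$. So the two balancing energies differ by at most $2\ep j(a_H)$. Both are $\Aff$-invariant, so they differ by at most $2\ep j_T(a_H)$. Apply \eqref{eq:coercive} to $w_k'$ with $2\ep<\gamma<\delta$. The energy associated with $w_k$ is then proper modulo $\Aff$, and it has a minimizer. \qed

\subsection{A surface with balanced metrics and no extremal metric}
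Della Vedova and Zuddas \cite{DVZ} found cscK blow-ups on which a $\C^*$-action has nonzero Chow weight. We take a surface with the same property and deform it in the direction in which that weight is positive.

Let $\Sigma$ be a curve of genus $2$, with distinct points $p_1,\dots,p_4$ and a line bundle of degree $10$. Let $z$ be the coordinate on $\P^1$. For $t\in\C$, let $X_t$ be the blow-up of $\Sigma\times\P^1$ at
$$
(p_1,0),\quad(p_2,t),\quad(p_3,\infty),\quad(p_4,\infty),
$$
with exceptional curves $\mathsf e_i$. Write $\mathsf f$ and $\mathsf h$ for the classes of $\{p\}\times\P^1$ and $\Sigma\times\{z\}$, and put
$$
L=10\,\mathsf f+6\,\mathsf h-\mathsf e_1-3\mathsf e_2-2\mathsf e_3-2\mathsf e_4.
$$
Then $L^2=102$ and $K_{X_t}\cdot L=0$. Our example is $X=X_1$. It is isomorphic to $X_t$ for all $t\neq0$. It has no holomorphic vector field, since such a field would come from one on $\P^1$ vanishing at $0$, $1$ and $\infty$.

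\medskip\noindent\emph{The central fibre.} The connected automorphism group of $X_0$ is $\C^*$. Let $\mathsf c=\mathsf h-\mathsf e_1-\mathsf e_2$ be the strict transform of $\{z=0\}$, so that $\mathsf c^2=-2$ and $L\cdot\mathsf c=6$. Every curve on $X_0$ degenerates to an invariant one. So the cone of curves is generated by $\mathsf c$, $\mathsf h-\mathsf e_3-\mathsf e_4$, the $\mathsf e_i$ and the $\mathsf f-\mathsf e_i$. It follows that $L-t\mathsf c$ is ample for $0\leq t<1$. By openness, $L$ is also ample on $X$.

Sections of $L^k$ are polynomials $\sum_{j=0}^{6k}s_jz^j$ whose coefficients are sections over $\Sigma$. On $X_0$, the coefficient $s_j$ ranges over a space of dimension
$$
n_j=10k-1-(k-j)_+-(3k-j)_+-2(j-4k)_+.
$$
Summing, $N_k=51k^2-1$ and $\sum_j(j-3k)n_j=k^3$. Let $\xi$ be the operator equal to $j/k$ on the $j$-th summand. It is of the form $\ell^{(k)}$, and
$$
\tau(\xi)=3+\frac1{51}+\frac1{51N_k}.
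$$
Comparing with \eqref{eq:RR}, we find that $\ell_{ex}=0$. We also find that the slope $Z_k^\infty$ of $Z_k$ on $X_0$ satisfies
\begin{equation}\label{eq:twist}
Z_k^\infty(a+c\,\xi)=Z_k^\infty(a)-c\,\ep_k,\qquad\ep_k=\frac{2k}{51N_k}.
\end{equation}

LeBrun and Singer \cite[Section 3]{LS} proved that on a blown-up ruled surface of genus at least $2$ with a $\C^*$-action, a K\"ahler class of zero total scalar curvature contains a scalar-flat metric if its Futaki invariant vanishes. So $(X_0,L)$ is cscK, and Theorem \ref{thm:A} applies to it. Since $\|\theta_k\|_{op}\to0$, there is $\gamma>0$ such that for large $k$
\begin{equation}\label{eq:X0}
Z_k^\infty(b)\geq\gamma\,j(b)\qquad\text{for all }b\in\cA_k(X_0)\text{ with }j(b)=j_T(b).
\end{equation}

\medskip\noindent\emph{Initial terms.} For a nonzero section $s$ of a line bundle on $X$, let $\ini(s)$ be its term of highest degree in $z$. Its coefficient is also the top coefficient of $s$ in powers of $z-1$. Hence $\ini(s)$ is a section of the corresponding bundle on $X_0$. The map $\ini$ is multiplicative, and $\dim\ini(W)=\dim W$ for a subspace $W$. For large $k$ the two surfaces have the same $N_k$, and both section rings of $L^k$ are generated in degree one.

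So $a\in\cA_k(X)$, with filtration $\cF^t$, determines $a_0\in\cA_k(X_0)$ with filtration $\ini(\cF^t)$. The two operators have the same eigenvalues, and $v_{a_0}\leq v_a$. By \eqref{eq:slope},
\begin{equation}\label{eq:gap}
Z_k^\infty(a)-Z_k^\infty(a_0)=2k\int_\R(v_a-v_{a_0})\,dt\geq0.
\end{equation}

Take first $\cF^t=\{\deg_z\leq-kt\}$. Then $a_0=-\xi$. This filtration extends multiplicatively to all levels, so $v_a=v_{a_0}$. Thus $Z_k^\infty(a)=\ep_k\to0$, while $j(a)=\tau(\xi)\geq3$. By Theorem \ref{thm:A}, $(X,L)$ has no extremal metric.

\medskip\noindent\emph{Chow stability.} Suppose that $(X,L^k)$ is not Chow stable for infinitely many $k$. By the Hilbert--Mumford criterion, for each such $k$ there is a non-scalar $a$ with $Z_k^\infty(a)\leq0$. Write $a_0=b+c\,\xi$ with $j(b)=j_T(b)$. By \eqref{eq:twist}, \eqref{eq:X0} and \eqref{eq:gap},
$$
\gamma\,j(b)\leq c\,\ep_k.
$$
As $a_0$ is not scalar, $c>0$. After rescaling $a$ and adding a constant, we have
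$$
a_0=\xi+b,\qquad b\leq0,\qquad\tau|b|=j(b)\to0.
$$
Then $Z_k^\infty(a_0)\geq-\ep_k$, and \eqref{eq:gap} yields
\begin{equation}\label{eq:nogap}
\int_\R(v_a-v_{a_0})\,dt\to0.
\end{equation}
The operators $b$ and $\xi$ commute, and $k\xi$ is the order of vanishing along $\mathsf c$. So for fixed $t\in[0,1)$, the space $\ini(\cF^t)$ is contained in $H^0(X_0,kL-\lceil kt\rceil\mathsf c)$, with codimension $o(k^2)$. From $a_0\leq\xi$ we also get
\begin{equation}\label{eq:upper}
v_{a_0}(t)\leq(L-t\mathsf c)^2/L^2\leq1-t/9.
\end{equation}
We will show that
\begin{equation}\label{eq:lower}
v_a(t)\geq1-4t^2-o(1)\qquad(0<t<1/2).
\end{equation}
Since $t/9>4t^2$ for small $t>0$, and $v_a\geq v_{a_0}$ everywhere, this contradicts \eqref{eq:nogap}.

For a nonzero subspace $W$ of sections of $L^k$, on either surface, write $kP_W$ for its moving part on a smooth blow-up that resolves its base points. Fix a flag valuation. The Newton--Okounkov body of $kP_W$ has area $k^2P_W^2/2$ \cite{KK}. It contains $\dim W$ lattice points, and it lies in the body of $kL$, so its perimeter is $O(k)$. Hence
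\begin{equation}\label{eq:okounkov}
\dim W\leq k^2P_W^2/2+O(k).
\end{equation}
Let $W_1=\cF^0$ and $W_2=\cF^{1/2}$, and put $P_i=P_{W_i}$ on a common blow-up $Y$ of $X$. Since $\dim W_1=N_k-o(k^2)$, we have $P_1^2\geq L^2-o(1)$. As $P_1\cdot L\leq L^2$, the Hodge index theorem gives $P_1\cdot L\to L^2$ and $P_1^2\to L^2$.

Next we show that $P_2\cdot L\to L^2$. Let $kD$ be the fixed divisor of $W_2$ on $X$, so that $P_2\cdot L=L^2-D\cdot L$. The initial term of its equation defines an effective divisor $kD_0$ on $X_0$, in the corresponding class, on which all of $\ini(W_2)$ vanishes. Write $D_0=y\mathsf c+D_1$, where $D_1$ does not contain $\mathsf c$. Consider the ample class $L'=L-\mathsf c/2$ and the moving part $P=P_{\ini(W_2)}$. We have
$$
P\cdot L'\leq L'^2-L'\cdot D_1,\qquad P^2\geq L'^2-o(1),
$$
the second inequality by \eqref{eq:okounkov}. The Hodge index theorem gives $L'\cdot D_1\to0$. So the class of the effective divisor $D_1$ tends to zero.

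On $X$, the classes $\mathsf h-\mathsf e_1$ and $\mathsf h-\mathsf e_2$ are disjoint $(-1)$-curves. The divisor $\mathsf q=(\mathsf h-\mathsf e_1)+(\mathsf h-\mathsf e_2)+\mathsf f$ meets each of its components nonnegatively, so it is nef on $X$. On $X_0$ we have $\mathsf q\cdot\mathsf c=-1$. Therefore
$$
0\leq\mathsf q\cdot D=\mathsf q\cdot D_0=-y+o(1).
$$
So $y\to0$ and $D\cdot L\to0$, as claimed.

The intersection form of $Y$ is negative definite on $L^\perp$. The component of $P_1$ in $L^\perp$ has square tending to $0$. That of $P_2$ has square at least $-L^2$, since $P_2^2\geq0$. Hence $P_1\cdot P_2\to L^2$. For a fixed rational $s\in(0,1)$, the class $P_s=(1-s)P_1+sP_2$ therefore satisfies
$$
P_s^2\geq(1-s^2)L^2-o(1).
$$
Write $s=p/q$. The space $W=W_1^{q-p}W_2^p\subset\cF^{s/2}V_{kq}$ generates the line bundle $kqP_s$. So $\bigoplus_mH^0(Y,mkqP_s)$ is a finite module over the algebra generated by $W$. For some $m_0$, each $t<s/2$ and all large $m$, it follows that
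$$
H^0(Y,mkqP_s)\subset W^{m-m_0}\,V_{kqm_0}\subset\cF^tV_{kqm}.
$$
Thus $v_a(t)\geq P_s^2/L^2$. Letting $s$ decrease to $2t$ gives \eqref{eq:lower}.

This contradiction shows that $(X,L^k)$ is Chow stable for all large $k$. By \cite{Zh} it has a balanced metric, and Corollary \ref{cor:D} is proved. \qed

\begin{thebibliography}{99}

\bibitem{AJL} V. Apostolov, S. Jubert and A. Lahdili, \emph{Weighted K-stability and coercivity with applications to extremal K\"ahler and Sasaki metrics}, Geom. Topol. 27 (2023).

\bibitem{Au} T. Aubin, \emph{\'Equations du type Monge--Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. 102 (1978).

\bibitem{BB} R. Berman and B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. 30 (2017).

\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).

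\bibitem{BBGZ} R. Berman, S. Boucksom, V. Guedj and A. Zeriahi, \emph{A variational approach to complex Monge--Amp\`ere equations}, Publ. Math. IH\'ES 117 (2013).

\bibitem{BBJ} R. Berman, S. Boucksom and M. Jonsson, \emph{A variational approach to the Yau--Tian--Donaldson conjecture}, J. Amer. Math. Soc. 34 (2021).

\bibitem{BDL} R. Berman, T. Darvas and C. H. Lu, \emph{Convexity of the extended K-energy and the large time behavior of the weak Calabi flow}, Geom. Topol. 21 (2017).

\bibitem{BlJ} H. Blum and M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).

\bibitem{BHJ} S. Boucksom, T. Hisamoto and M. Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017); \emph{Uniform K-stability and asymptotics of energy functionals in K\"ahler geometry}, J. Eur. Math. Soc. 21 (2019).

\bibitem{BJ} S. Boucksom and M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, arXiv:2509.15016.

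\bibitem{CC} X. Chen and J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics, I: A priori estimates; II: Existence results}, J. Amer. Math. Soc. 34 (2021).

\bibitem{Dar} T. Darvas, \emph{The Mabuchi geometry of finite energy classes}, Adv. Math. 285 (2015).

\bibitem{DZ} T. Darvas and K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, preprint (2025).

\bibitem{DVZ} A. Della Vedova and F. Zuddas, \emph{Scalar curvature and asymptotic Chow stability of projective bundles and blowups}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem{Don01} S. K. Donaldson, \emph{Scalar curvature and projective embeddings, I}, J. Differential Geom. 59 (2001).

\bibitem{Don05} S. K. Donaldson, \emph{Scalar curvature and projective embeddings, II}, Q. J. Math. 56 (2005).

\bibitem{Fine} J. Fine, \emph{Quantisation and the Hessian of Mabuchi energy}, arXiv:1009.4543.

\bibitem{Has} Y. Hashimoto, \emph{Quantisation of extremal K\"ahler metrics}, arXiv:1508.02643.

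\bibitem{He} W. He, \emph{On Calabi's extremal metrics and properness}, arXiv:1801.07636.

\bibitem{KK} K. Kaveh and A. G. Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. 176 (2012).

\bibitem{LS} C. LeBrun and M. Singer, \emph{Existence and deformation theory for scalar-flat K\"ahler metrics on compact complex surfaces}, Invent. Math. 112 (1993).

\bibitem{Li} C. Li, \emph{Geodesic rays and stability in the cscK problem}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{MM} X. Ma and G. Marinescu, \emph{Holomorphic Morse inequalities and Bergman kernels}, Birkh\"auser, 2007.

\bibitem{Mab} T. Mabuchi, \emph{Asymptotic polybalanced kernels on extremal K\"ahler manifolds}, Asian J. Math. 22 (2018).

\bibitem{Mum} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. 23 (1977).

\bibitem{RTZ} Y. A. Rubinstein, G. Tian and K. Zhang, \emph{Basis divisors and balanced metrics}, arXiv:2008.08829.

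\bibitem{ST} Y. Sano and C. Tipler, \emph{A moment map picture of relative balanced metrics on extremal K\"ahler manifolds}, arXiv preprint (March 2017).

\bibitem{Sey} R. Seyyedali, \emph{Relative Chow stability and extremal metrics}, Adv. Math. 316 (2017).

\bibitem{Tian} G. Tian, \emph{On a set of polarized K\"ahler metrics on algebraic manifolds}, J. Differential Geom. 32 (1990).

\bibitem{Tru} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, with an appendix by S. Boucksom, arXiv:2605.30063.

\bibitem{Yao} Y. Yao, \emph{The maximal destabilizers for Chow and K-stability}, arXiv:2511.16401.

\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

\bibitem{Zh} S. Zhang, \emph{Heights and reductions of semi-stable varieties}, Compositio Math. 104 (1996).

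\end{thebibliography}

\end{document}
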